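# Exact Scaling Limit of Finite-Size Fluctuations at Marginal Stability in Long-Range Hamiltonian Systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Near a collisionless instability threshold, the finite-size fluctuations of a long-range system have so far been described by a phenomenological Langevin equation. We derive their exact law from the $N$-body dynamics, for particles on a circle with any smooth pair potential. The order parameter, multiplied by $N^{2/5}$ and followed over times of order $N^{1/5}$, converges to the unique global solution of a Single Wave Model with white-noise initial data. We prove that this universal process has tails $\exp(-\Theta(|a|^{5/2}))$ at every positive time, and that the crossover to Gaussian fluctuations occurs at rates of order $N^{-1/5}$. The conjectured exponents $4/5$, $1/5$ and $5/2$ are therefore exact.

***Introduction.*** Plasmas and stellar systems made of $N$ particles obey a Vlasov equation when $N$ is large. On bounded time intervals the corrections are Gaussian and of order $N^{-1/2}$ [1], and near a stable state this Gaussian field becomes stationary at large times [2]. At an instability threshold one mode loses its Landau damping. It then accumulates the discreteness noise until nonlinear effects intervene.

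Simulations of the Hamiltonian mean-field (HMF) model showed that the amplitude $A$ of this mode has an anomalous variance [3]. Yamaguchi and Barré [4] accounted for it by postulating

$$\frac{dA}{dt}=\lambda A-c_{3/2}A|A|^{1/2}+N^{-1/2}\times\text{white noise}.\tag{1}$$

This gives a variance $N^{-\rho}$, a time scale $N^{\nu}$ and tails $\exp(-|a|^\mu)$ for the scaled amplitude, with $\rho=4/5$, $\nu=1/5$ and $\mu=5/2$. Their simulations gave $\rho\simeq0.78$ and $0.89$ in two models. They left the exact exponents as an open problem, and suggested looking for a discrete version of the Single Wave Model (SWM), the normal form of the bifurcation [5–7].

Four questions follow. (i) *Does the scaled order parameter have a limit, and which equation governs it?* (ii) *Are the predicted $\rho$ and $\nu$ exact?* (iii) *What is the true tail of the distribution?* (iv) *Where does Gaussian behavior stop?*

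We answer them with proofs, starting from Hamilton's equations. The first result is convergence to an SWM whose initial datum contains a phase-space white noise. Unlike Eq. (1), it has memory, and its noise is advected by the wave. The second result, a consequence of the first, is that $\rho=4/5$ and $\nu=1/5$, with no logarithmic corrections. The third is $\mu=5/2$, with upper and lower bounds. The fourth is a Gaussian limit on all time scales between $1$ and $N^{1/5}$.

Earlier rigorous results concern other regimes. Particle dynamics has been controlled over times polynomial in $N$ near stable states [8,9], and the breakdown of the mean-field limit is known near unstable ones [10]. At marginal stability, the linear theory of the bifurcating steady states was recently developed for $N=\infty$ [11]. The SWM was obtained in [6,7] by formal matched asymptotics, without noise. Spontaneous emission by discrete particles is treated perturbatively in [12]. Non-Gaussian critical limits are known for dissipative mean-field systems [13], where the limit is a finite-dimensional diffusion.

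***An exact equation for the order parameter.*** Consider

$$H=\sum_{j=1}^N\frac{p_j^2}{2}-\frac{J}{2N}\sum_{j,k=1}^N\sum_{n\ge1}u_n\cos n(q_j-q_k),\qquad A=\frac1N\sum_je^{iq_j}.\tag{2}$$

The real coefficients $u_n$ have arbitrary signs and decay faster than any power of $n$. The particles are initially independent, with density $F(p)/2\pi$, where $F$ is a Schwartz function. At $J=1$ the spectral functions are

$$\Lambda_n(\lambda)=1-\int_0^\infty G_n(t)e^{-\lambda t}dt,\qquad G_n(t)=\frac{n^2u_nt}{2}\int F(p)e^{inpt}dp .$$

We assume that $J=1$ is a nondegenerate threshold, viewed in the frame of the marginal wave:

**(H)** The only zero of any $\Lambda_n$ in ${\rm Re}\,\lambda\ge0$ is $\Lambda_1(0)=0$. Moreover $F(0)>0$ and $\kappa=-F''(0)\ne0$.

Since $\Lambda_1=1+\frac{u_1}{2}\int F'(p)(p+i\lambda)^{-1}dp$, the Plemelj formula gives $F'(0)=0$ and

$$\gamma:=\frac{\Lambda_1'(0)}{u_1\kappa}=\frac\pi2+i\alpha,\qquad \alpha=-\frac1{2\kappa}\,{\rm pv}\!\int\frac{F''(p)}{p}dp .$$

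Fix $\epsilon\in\mathbb R$. For small $\delta>0$, set

$$\frac1J=1-u_1\kappa\epsilon\delta,\qquad \tau=\delta t,\qquad (x,v)=(q,p/\delta),\qquad a^N(\tau)=\frac{u_1A(\tau/\delta)}{\delta^2}.\tag{3}$$

For $\epsilon>0$ the unstable eigenvalue is $\lambda\simeq\epsilon\delta/\gamma$. The critical scale and the relative noise strength are

$$\delta_N=\left(\frac{F(0)}{\kappa^2N}\right)^{1/5},\qquad\sigma=(\delta_N/\delta)^{5/2}.$$

Let $dz=dx\,dv/2\pi$, and let $\xi$ be a real white noise on $L^2(dz)$. Formally, the limit at $\delta=\delta_N$ is

$$\begin{gathered}\partial_\tau f+v\partial_xf+E\,\partial_vf=0,\qquad E={\rm Im}(ae^{-ix}),\qquad f|_{\tau=0}=-\tfrac12v^2+\xi,\\ i\alpha\dot a-\epsilon a=\int e^{ix}\left[f+\tfrac12v^2-{\rm Re}(\bar ae^{ix})\right]dz,\qquad a(0)=0.\end{gathered}\tag{4}$$

To make this precise, let $(X_\tau,V_\tau)$ be the area-preserving flow $\dot X=V$, $\dot V=E(\tau,X)$ starting from $(x,v)$. A superscript $0$ refers to the free flow $X^0_\tau=x+v\tau$. For any $K>0$,

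$$e^{iX}=(\partial_\tau+K)\theta+\chi,\qquad\theta=\frac{e^{iX}}{K+iV},\qquad\chi=\frac{iE(\tau,X)e^{iX}}{(K+iV)^2}.\tag{5}$$

With $r=(V^2-v^2)/2$ and its linearization $r^1=v\int_0^\tau E(s,X_s^0)ds$, define

$$Q=\int(r\theta-r^1\theta^0)dz,\quad P=\int r\chi\,dz,\quad\mathcal D[a]=Q+\int_0^\tau(KQ+P)ds,\quad\Psi_\tau=\int_0^\tau e^{iX_s}ds .$$

Appendix A shows that these integrals converge absolutely and that $\mathcal D$ is independent of $K$. It also defines $\xi(\Psi_\tau)$ for all continuous paths $a$ simultaneously. The precise, time-integrated form of Eq. (4) is

$$\boxed{\ \gamma\,a(\tau)=\epsilon\int_0^\tau a\,ds+\mathcal D[a](\tau)+\xi(\Psi_\tau).\ }\tag{6}$$

The free part of the noise, $B(\tau)=\xi(\Psi^0_\tau)$, is a complex Brownian motion with $\mathbb E|B(\tau)|^2=2\pi\tau$.

**Theorem 1.** *Equation (6) has almost surely a unique continuous solution $a$ on $[0,\infty)$. Under (H), the following limits hold in law in $C([0,T])$, for every $T$, as $N\to\infty$.*

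*(a) If $\delta=\delta_N$, then $a^N\to a$.*

*(b) If $\delta\to0$ and $\delta/\delta_N\to\infty$, then $a^N/\sigma$ converges to the Gaussian process defined by $\gamma\,dy=\epsilon y\,d\tau+dB$, $y(0)=0$.*

The limit depends on the model only through $\epsilon$ and $\alpha$, and $\alpha=0$ for every even $F$. Part (b) answers question (iv).

The scaling laws follow from part (a) by the continuous mapping theorem. Let $t_N=T/\delta_N$. The time-averaged variance $t_N^{-1}\int_0^{t_N}|A|^2dt$, multiplied by $N^{4/5}$, converges in law to a constant times $\int_0^T|a|^2$. This limit is finite. It is also almost surely positive, because $a\equiv0$ would force $B\equiv0$. Likewise the periodogram $t_N^{-1}\big|\int_0^{t_N}|A|e^{-i\omega t}dt\big|^2$, multiplied by $N^{3/5}$, converges in law at fixed $N^{1/5}\omega$. This is the spectral scaling form proposed in [4].

***Distribution of the order parameter.*** The nonlinearity $\mathcal D[a]$ is $O(\|a\|^2)$ for small $a$, so Eq. (6) contains no term $a|a|^{1/2}$. Nevertheless its tail exponent is the one suggested by Eq. (1).

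**Theorem 2.** *There are absolute constants $k_1,k_2>0$ such that, for all $T>0$, $\epsilon$ and $\alpha$, and all $R\ge R_0(T,\epsilon,\alpha)$,*

$$e^{-k_2|\gamma|^2R^{5/2}}\le\mathbb P\big(|a(T)|\ge R\big)\le\mathbb P\Big(\sup_{[0,T]}|a|\ge R\Big)\le e^{-k_1R^{5/2}}.\tag{7}$$

In particular, at no positive time is the law Gaussian or of the equilibrium form $\exp(-k|a|^4)$.

The mechanism is a Casimir constraint. To sustain an amplitude $a$, the distribution must stay close to ${\rm Re}(\bar ae^{ix})-v^2/2$. This function is positive and of order $|a|$ on an area of order $|a|^{1/2}$. Transport cannot make the background $-v^2/2$ positive, so the noise must supply the excess, at a cost $|a|^2\,|a|^{1/2}$. The difficulty in proving this is that the flow depends on the noise it transports. Appendices B and C deal with this and prove global existence and the upper bound. Appendix D proves the lower bound, and Appendix E the convergence.

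***Hamiltonian mean-field model.*** Here $u_1=1$ and the other $u_n$ vanish. A rescaling of time and momentum maps a Maxwellian of inverse temperature $\beta$ to $F=\pi^{-1/2}e^{-p^2}$ with $J=\beta/2$. The kernel $G_1=\frac t2e^{-t^2/4}$ is a probability density. Its Laplace transform therefore has modulus less than one for ${\rm Re}\,\lambda\ge0$, $\lambda\neq0$, and (H) holds. The theorems thus cover the HMF setting of [4], with

$$\gamma=\frac\pi2,\qquad\delta_N=\Big(\frac{\sqrt\pi}{4N}\Big)^{1/5},\qquad\epsilon\delta=\frac{\sqrt\pi}{2}\Big(1-\frac2\beta\Big).$$

At $\beta=2$ and for $1\ll t\ll N^{1/5}$, the magnetization is asymptotically Gaussian with variance $2t/(\sqrt\pi N)$. As a check on the constants, for $\epsilon<0$ the stationary variance of $y$ is $2/|\epsilon|$. To leading order this corresponds to the equilibrium value $1/[N(1-\beta/2)]$ for $|A|^2$.

***Conclusion.*** The critical fluctuations of the systems (2) converge to the process (6), whose exponents are exactly $\rho=4/5$, $\nu=1/5$ and $\mu=5/2$. The convergence is in law and on bounded intervals of $\tau$. We do not prove convergence of ensemble moments, and Eq. (7) concerns the limit process. Times $t\gg N^{1/5}$, singular interactions and the Euler-like model of [4] are not covered. Equation (6) provides an $N$-independent setting in which to study the shape of the spectra observed there.

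---

## End Matter

### Appendix A: Estimates on the flow

We allow a force $E=\sum_nn\,{\rm Im}(a_ne^{-inx})$, where $\mathbf a=(a_n)$ is continuous in time for the norm $|\mathbf a|^2=\sum n^{20}|a_n|^2$. Write $\|\cdot\|_p$ for the norm of $L^p(dz)$, $\langle\phi,\psi\rangle=\int\phi\psi\,dz$, and

$$Y=X-X^0,\qquad U=V-v=\dot Y,\qquad U^1=\int_0^\tau E(s,X^0_s)ds .$$

Let $\Phi_\tau[\mathbf a]$ take values in a Banach space and be continuous in $\tau\in[0,T]$. We call it *tame* if, for paths bounded by any given $R$,

$$\|\Phi_\tau[\mathbf a]-\Phi_\tau[\tilde{\mathbf a}]\|\le C_{R,T}\|\mathbf a-\tilde{\mathbf a}\|_{L^2(0,\tau)} .$$

We call it *quadratic* if in addition $\|\Phi_\tau[\mathbf a]\|\le C_{R,T}\|\mathbf a\|^2_{L^2(0,\tau)}$. Bounded bilinear products of tame maps are tame, and they are quadratic if both factors vanish at $\mathbf a=0$. Let $\mathcal X$ be the Hilbert space $\{\phi:\phi,v\phi\in H^2\}$.

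**Lemma 1.** *(a) $Y$ and $U$ are tame in $C_b^2$ and in $H^2$, and $U-U^1$ is quadratic in $L^1$.*

*(b) $\Psi-\Psi^0$ is tame in $\mathcal X$.*

*(c) $\mathcal D$ is quadratic and independent of $K$.*

*(d) For a single harmonic with $|a|\le R$, one has $\|e^{iY_\tau}-1\|_2\le4\sqrt\pi RT^{3/2}$ on $[0,T]$.*

*Proof.* (a) Tameness in $C_b^2$ follows from Gronwall's lemma applied to $Y_\tau=\int_0^\tau(\tau-s)E(s,X_s^0+Y_s)ds$ and its derivatives. Put $I_n=n\int_0^\tau a_ne^{-inX^0}ds$. Plancherel's identity in $v$ gives $\|I_n\|_{H^2}\le Cn^3\|a_n\|_{L^2(0,\tau)}$. We have $U^1=\sum_n{\rm Im}\,I_n$, and an integration by parts gives

$$U-U^1=\sum_n{\rm Im}\Big[I_n(e^{-inY}-1)+in\int_0^\tau I_ne^{-inY}U\,ds\Big].\tag{A1}$$

Estimating $I_n$ in $H^2$ and the other factors in $C_b^2$ shows that $U$, hence $Y$, is tame in $H^2$. The sums converge because the constants are $O(n^7)$. Each term of (A1) then contains two factors that are tame in $L^2$ and vanish at $\mathbf a=0$.

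(b) Apply (a) to

$$\Psi-\Psi^0=\int_0^\tau e^{iX^0}(e^{iY}-1)ds,\qquad v(\Psi-\Psi^0)=-ie^{iX^0}(e^{iY}-1)-\int_0^\tau Ue^{iX}ds.\tag{A2}$$

(c) We treat at the same time a regularization needed in Appendix E. Let $\varphi_\delta(v)=-F'(\delta v)/(\kappa\delta)$ and $\varphi_0(v)=v$. Uniformly in $\delta\le1$, $|\varphi_\delta|\le C|v|$ and $\varphi_\delta',\varphi_\delta''$ are bounded. Put

$$r_\delta=\int_v^V\varphi_\delta=\varphi_\delta(v)U+\omega_\delta U^2,\qquad\omega_\delta=\int_0^1(1-s)\varphi_\delta'(v+sU)ds,\qquad r^1_\delta=\varphi_\delta(v)U^1 .$$

Define $\mathcal D_\delta$ from $r_\delta,r_\delta^1$ as before, so that $\mathcal D_0=\mathcal D$. We have

$$\begin{aligned}r_\delta\theta-r_\delta^1\theta^0&=\varphi_\delta\theta^0(U-U^1)+\varphi_\delta(\theta-\theta^0)U+\omega_\delta\theta U^2,\\(K+iv)(\theta-\theta^0)&=e^{iX}-e^{iX^0}-iU\theta .\end{aligned}\tag{A3}$$

By (a), the first line is quadratic in $L^1$. Also $r_\delta\chi$ is the product of $E(\tau,X)$, of $U$, and of a factor tame in $L^2$. So $\mathcal D_\delta$ is quadratic, uniformly in $\delta$.

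For fixed $\mathbf a$, $\mathcal D_\delta\to\mathcal D$ uniformly in $\tau$. Indeed $\varphi_\delta/(K+iv)$ and $\omega_\delta$ converge boundedly and locally uniformly, and they multiply functions that range over a compact subset of $L^1$.

For $\delta>0$, area preservation gives $\langle\dot r_\delta,\theta\rangle=\langle\dot r_\delta^1,\theta^0\rangle$. Hence, by Eq. (5),

$$\mathcal D_\delta(\tau)=\int_0^\tau\!\!\int\big(r_\delta e^{iX}-r_\delta^1e^{iX^0}\big)dz\,ds,\tag{A4}$$

which does not involve $K$.

(d) Equation (A1) gives $|U|\le|I_1|+\int_0^\tau|I_1||U|$. Let $m(v)^2=T\int_0^T|I_1|^2ds$. Gronwall's lemma yields $|Y|\le m+m^2e^m$. Treating $m\le1$ and $m>1$ separately, $|e^{iY}-1|\le4m$. By Plancherel, $\int m^2dz\le\pi R^2T^3$. ∎

Evaluation at $(x,v)$ has norm at most $C/(1+|v|)$ on $\mathcal X$. The embedding $\mathcal X\subset L^2$ is therefore Hilbert–Schmidt, and $\xi\in\mathcal X'$ almost surely. We define

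$$\xi(\Psi_\tau)=B(\tau)+\xi(\Psi_\tau-\Psi_\tau^0).$$

Equation (6) then reads $a=\mathcal Ta$ with $\mathcal T$ tame, and Gronwall's lemma gives uniqueness.

Let $\Pi$ be the projection onto the disc $|a|\le R$. Picard iteration gives a solution of $a^R=\Pi\mathcal Ta^R$ on $[0,T]$. It solves Eq. (6) up to the first time $\tau_R$ at which $|a^R|=R$. Global existence and the upper bound in Eq. (7) both follow from

$$\mathbb P(\tau_R\le T)\le e^{-k_1R^{5/2}}\quad\text{for large }R,\tag{A5}$$

which is proved in the next two appendices.

### Appendix B: Energy–Casimir inequality

We use a weighted version of the energy–Casimir method [14]. In Appendices B and C, $K=R^2$ and $w(v)=K^2/(K^2+v^2)$. Unless subscripted, constants $C$ depend only on $T,\epsilon,\alpha$. For real $\zeta\in L^2$ put

$$\Xi(\zeta)=\int w\zeta^2dz+K\sup_{\tau\le T}|\langle\zeta,\theta^0_\tau\rangle|^2 .$$

**Lemma 2.** *Let $a$ be Lipschitz on $[0,\tau_*]\subset[0,T]$, with $a(0)=0$, $|a|\le R$ and $|a(\tau_*)|\ge3R/4$. Suppose that*

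$$\gamma a=\epsilon\int_0^\tau a\,ds+\mathcal D[a]+\langle\zeta,\Psi_\tau\rangle+e(\tau),\qquad|e|\le R^{-3}.\tag{B1}$$

*If $R\ge R_0(T,\epsilon,\alpha)$, then $\Xi(\zeta)\ge k_0R^{5/2}$, where $k_0>0$ is an absolute constant.*

*Proof.* We may assume $\Xi\le R^{5/2}$. Split $a=b+c$, where

$$\dot b=Kc,\qquad b(0)=b_0=\frac{\langle\zeta,\theta_0^0\rangle}{\bar\gamma-\epsilon/K}.$$

Then $K|b_0|^2\le\Xi$, $|b|\le R$ and $|c|\le2R$. Define

$$g=\zeta+r-{\rm Re}(\bar be^{iX}),\qquad g^0=\zeta+r^1-{\rm Re}(\bar be^{iX^0}),\qquad\mathcal C_\tau=\int_0^\tau ce^{-iX^0}ds .$$

Differentiation gives

$$\dot g=-{\rm Re}\big[c\,(K+iV)e^{-iX}\big],\qquad g^0_\tau=g_0-{\rm Re}\big[(K+iv)\mathcal C_\tau\big].\tag{B2}$$

Let $\mathcal E=\frac12\int w(V)g^2dz$ and $\mathcal E^*=\sup_{[0,\tau_*]}\mathcal E$.

*Step 1: the self-consistency relation.* Below, pv denotes the limit of integrals over $|v|\le L$. For $\tau>0$, Dirichlet's integral gives

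$${\rm pv}\!\int g^0\theta^0dz=\langle\zeta,\theta^0\rangle-\pi b_0e^{-K\tau}-\tfrac\pi2c.\tag{B3}$$

The convergence is bounded in $\tau$, because $c$ is Lipschitz. The terms containing $b$ in $g\theta$ and in $g^0\theta^0$ have the same principal value, by area preservation and $|U|\le RT$. Hence

$$Z:={\rm pv}\!\int g\theta\,dz=Q+\langle\zeta,\theta\rangle-\pi b_0e^{-K\tau}-\tfrac\pi2c .$$

Set $D=Z-i\alpha c+\epsilon b/K$. The choice of $b_0$ gives $D(0^+)=0$. We have $(\partial_\tau+K)c=\dot a$ and $(\partial_\tau+K)b=Ka$. Equations (5) and (B1) then give, in the sense of distributions,

$$(\partial_\tau+K)D=-\langle\zeta+r,\chi\rangle-\dot e=-\langle g,\chi\rangle-\dot e .$$

The last equality holds because a product of three first harmonics in $X$ has zero mean. Since $|\chi|\le Rw(V)/K^2$ and $\int w\,dz=\pi K$, we obtain

$$|D|\le R^{-4}\sqrt{2\pi\mathcal E^*}+2R^{-3}.\tag{B4}$$

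*Step 2: the energy.* By (B2), $w(V)\dot g=-K^2{\rm Re}(\bar c\theta)$. Therefore

$$\dot{\mathcal E}=\tfrac12\int w'(V)Eg^2dz-K^2{\rm Re}(\bar cZ)=\tfrac12\int w'(V)Eg^2dz-K^2{\rm Re}(\bar cD)+\frac\epsilon2\frac{d|b|^2}{d\tau}.$$

Using $|w'|\le w/K$ and (B4),

$$\mathcal E^*\le\mathcal E(0)+(T/R)\mathcal E^*+2TR\sqrt{2\pi\mathcal E^*}+CR^2 .$$

Moreover $\mathcal E(0)\le\int w\zeta^2dz+\frac\pi2K|b_0|^2\le2\Xi$. So, for large $R$,

$$\mathcal E^*\le4\Xi+CR^2\le CR^{5/2}.\tag{B5}$$

*Step 3: mean-square bounds.* Let $[s,s']$ have length at most $\ell=1/(4\sqrt R)$. For any real function $\psi$ and any $y\in L^2(s,s')$,

$$\tfrac34\sqrt\pi\,\|y\|\le\Big\|{\rm Re}\Big(e^{i\psi(V_s)}\int_s^{s'}ye^{-iX}d\tau\Big)\Big\|_2\le\tfrac54\sqrt\pi\,\|y\|.\tag{B6}$$

Indeed, for free motion started at time $s$, the middle term equals $\sqrt\pi\|y\|$ by Plancherel. By Lemma 1(d), the error is at most $4\sqrt\pi R\ell^2\|y\|$.

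Integrate (B2) over $[s,s']$. Replacing $K+iV$ by $K+iV_s$ changes $w(V_s)^{1/2}(g_{s'}-g_s)$ in $L^2$ by at most $\sqrt{\pi K}R\ell^{3/2}\|c\|=o(K)\|c\|$. Also $w(V_s)^{1/2}|K+iV_s|=K$ and $w(V_s)\le2w(V_{s'})$. The lower bound in (B6) thus gives

$$K\|c\|_{L^2(s,s')}\le\|w(V_s)^{1/2}(g_{s'}-g_s)\|_2\le4\sqrt{\mathcal E^*}.$$

The upper bound gives $\|V_{s'}-V_s\|_2\le3R\ell^{1/2}$. Summing over $O(R^{1/2})$ intervals,

$$\|c\|_{L^2(0,\tau_*)}\le CR^{-1/2},\qquad\|U\|_2+\|Y\|_2\le CR^{5/4}.\tag{B7}$$

*Step 4: a pointwise bound on $c$.* Write

$$Z={\rm pv}\!\int g^0\theta^0dz+\langle g,\theta-\theta^0\rangle+\langle g-g^0,\theta^0\rangle .$$

Since $|\theta-\theta^0|\le w(V)^{1/2}(|Y|+|U|/K)/K$, the second term is $O(R^{1/2})$. For the third, integration by parts in (B2) gives

$$g-g^0=-{\rm Re}\int_0^\tau(\mathcal C_\tau-\mathcal C_s)\,\partial_s\big[(K+iV)e^{-iY}\big]ds .$$

The derivative, multiplied by $|\theta^0|$, is bounded by $R/|K+iv|+2|U|$, whose $L^2$ norm is $O(R^{5/4})$. Also $\|\mathcal C\|_2\le CR^{-1/2}$ by (B7). The third term is thus $O(R^{3/4})$. Inserting (B3) and $Z=D+i\alpha c-\epsilon b/K$, we find

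$$\gamma c=\langle\zeta,\theta^0\rangle-\pi b_0e^{-K\tau}+O(R^{3/4})=O(R^{3/4}).$$

Hence $|b(\tau_*)|\ge R/2$.

*Step 5: the Casimir constraint.* By the definition of $g$,

$${\rm Re}(\bar be^{iX})-\tfrac12V^2=\zeta-g-\tfrac12v^2\le\zeta-g .$$

Where the left side is positive, $|V|$ and $|v|$ are at most $\sqrt{2R}+RT\le K$, so $w(V)$ and $w(v)$ are at least $1/2$. Square and integrate over this set at time $\tau_*$. Area preservation and (B5) give

$$(R/2)^{5/2}\int\big(\cos x-\tfrac12v^2\big)_+^2dz\le4\Xi+8\mathcal E^*\le36\,\Xi+CR^2 .$$

This proves the lemma. ∎

### Appendix C: Global existence and upper bound

White noise is not in $L^2$, so Lemma 2 does not apply to $\xi$. We replace $\xi$ by the part of it that the wave actually probes. The tools are sequential Gaussian conditioning, as in [15], and a likelihood-ratio argument from the theory of self-normalized processes [16].

*Step 1: a delayed scheme.* Let $T/\Delta$ be an integer. Let $a^\Delta$ be piecewise linear, with $a^\Delta(0)=0$ and

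$$a^\Delta((j+1)\Delta)=\Pi(\mathcal Ta^\Delta)(j\Delta).$$

Delayed interpolation is causal, has norm one, and converges to the identity on continuous paths starting at $0$. By tameness and Gronwall's lemma, $a^\Delta\to a^R$ uniformly as $\Delta\to0$, almost surely. From now on the flow is that of $a^\Delta$.

The scheme uses $\xi$ only through the test functions ${\rm Re}\,\Psi_{j\Delta}$ and ${\rm Im}\,\Psi_{j\Delta}$, $j\le T/\Delta$. Each is determined by the values of $\xi$ on the preceding ones. Orthonormalize them in order, obtaining $\phi_k$ with span $W$, and put $n_k=\xi(\phi_k)$. If a test function is redundant, take $\phi_k=0$ and draw a standard normal $n_k$ independently.

By induction, the $n_k$ are independent standard normal variables. Conditionally on them, $\xi$ is the sum of

$$\zeta=\sum_kn_k\phi_k\in L^2$$

and a white noise on $W^\perp$.

The process $(\xi-\zeta)(\Psi_\tau)$ is thus conditionally centered Gaussian, and it vanishes on the grid. Since $|\Psi_\tau-\Psi_s|\le C_R\min(|\tau-s|,1/|v|)$, its increments have variance at most $C_R|\tau-s|$. By Kolmogorov's criterion it tends to zero uniformly, in probability.

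On the event $\tau_R\le T$, the pair $(a^\Delta,\zeta)$ therefore satisfies (B1) on $[0,\tau_R]$ with an error tending to zero in probability. Lemma 2 gives

$$\mathbb P(\tau_R\le T)\le\limsup_{\Delta\to0}\mathbb P\big(\Xi(\zeta)\ge k_0R^{5/2}\big).\tag{C1}$$

*Step 2: counting the probed directions.* Let $M_{kl}=\int w\phi_k\phi_l\,dz$, so that $0\le M\le1$. Define the real-linear operator $Sy=\int_0^T{\rm Re}(\bar ye^{iX})d\tau$ on $L^2([0,T];\mathbb C)$. Then $W$ is the image under $S$ of the step functions of the grid. By Plancherel and Lemma 1(d),

$$\|S^0y\|_2=\sqrt\pi\|y\|,\qquad\|S-S^0\|_{\rm HS}^2\le16\pi R^2T^4,\qquad\|w^{1/2}S\|^2_{\rm HS}=\pi KT .$$

Take a singular value decomposition of $S$ on the step functions. Singular vectors with singular value at least $1$ contribute at most $\pi KT$ to ${\rm tr}\,M$. The others satisfy $\|(S-S^0)y\|_2^2\ge(\sqrt\pi-1)^2>1/2$. There are thus at most $32\pi R^2T^4$ of them, and each contributes at most $1$. Hence ${\rm tr}\,M\le CR^2$, for every realization and every $\Delta$.

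*Step 3: exponential moments.* The leading $k\times k$ block of $M$ depends only on $n_1,\dots,n_{k-1}$. Therefore

$$\det[2\pi(1+M)]^{-1/2}\exp\big[-\tfrac12n^{\mathsf T}(1+M)^{-1}n\big]$$

is a product of normal densities in the successive $n_k$, whose means and variances depend only on the earlier variables. It integrates to one. Dividing by the standard normal density,

$$\mathbb E\Big[\det(1+M)^{-1/2}\exp\big(\tfrac12n^{\mathsf T}M(1+M)^{-1}n\big)\Big]=1 .$$

Now $M(1+M)^{-1}\ge M/2$, $\det(1+M)\le e^{{\rm tr}M}$ and $n^{\mathsf T}Mn=\int w\zeta^2dz$. So

$$\mathbb E\exp\Big(\tfrac14\int w\zeta^2dz\Big)\le e^{CR^2}.\tag{C2}$$

Finally, $s\mapsto\sqrt K\,\xi(\theta^0_{s/K})$ is a stationary Ornstein–Uhlenbeck process with covariance $\pi e^{-|s-s'|}$. Its supremum on a unit interval has Gaussian tails. Since $\langle\zeta,\theta^0_\tau\rangle$ is the conditional mean of $\xi(\theta_\tau^0)$, Jensen's inequality gives, for an absolute $k>0$,

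$$\mathbb E\exp\Big(kK\sup_{\tau\le T}|\langle\zeta,\theta^0_\tau\rangle|^2\Big)\le C(1+KT).\tag{C3}$$

Since $R^2=o(R^{5/2})$, Markov's inequality and (C1)–(C3) prove (A5). ∎

### Appendix D: Lower bound

We keep the noise small and shift it so that the amplitude grows just before time $T$. Let $\eta\le1$ be a small absolute constant. Set $\ell=\sqrt{\eta/R}$, $s=T-\ell$, and

$$h=S^0y,\qquad y=\frac{3\gamma R}{2\pi\ell}\mathbf 1_{[s,T]} .$$

Then $\|h\|_2^2\le|\gamma|^2R^2/\ell$, $\|h\|_\infty\le|\gamma|R$, and $\langle h,\Psi^0_\tau\rangle=\frac32\gamma R(\tau-s)_+/\ell$.

Choose $C_0$ with $\mathbb P(\|\xi\|_{\mathcal X'}\le C_0)\ge1/2$, and let

$$\mathcal K=\Big\{\|\xi\|_{\mathcal X'}\le C_0,\ \sup_{[0,T]}|B|\le R^{-6/5}\Big\}.$$

Closed symmetric convex sets are positively correlated under a centered Gaussian measure [17]. Together with the small-ball bound $\mathbb P(\sup|B|\le\varepsilon)\ge e^{-C/\varepsilon^2}$, this gives $\mathbb P(\mathcal K)\ge\frac12e^{-CR^{12/5}}$. Since $\mathcal K$ is symmetric, the Cameron–Martin formula and Jensen's inequality give

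$$\mathbb P(\xi-h\in\mathcal K)\ge\tfrac12\exp\Big(-\frac{|\gamma|^2}{2\sqrt\eta}R^{5/2}-CR^{12/5}\Big).$$

As $12/5<5/2$, it suffices to show that $|a(T)|\ge R$ on this event.

*Before time $s$.* Here $\langle h,\Psi^0_\tau\rangle=0$. Let $Y^1=\int_0^\tau U^1$. The function $he^{iX^0}Y^1$ is odd under $x\to x+\pi$, so

$$\langle h,\Psi_\tau\rangle=\int_0^\tau\big\langle h,e^{iX^0}(e^{iY}-1-iY^1)\big\rangle d\tau' .$$

As long as $|a|\le1/R$, Lemma 1(a) bounds this by $CR\|a\|^2_{L^2(0,\tau)}\le C\|a\|_{L^2(0,\tau)}$. Equation (6) then gives $|a(\tau)|\le CR^{-6/5}+C\|a\|_{L^2(0,\tau)}$. By Gronwall's lemma and continuity, $|a|\le CR^{-6/5}$ on $[0,s]$.

*After time $s$.* We work as long as $|a|\le2R$. The symbol $\lesssim$ hides absolute constants, for large $R$. We have $\int_0^\tau\|I_1\|_\infty\lesssim1$, so (A1) and Gronwall's lemma give $\|U_\tau\|_2\lesssim\|a\|_{L^2(0,\tau)}$. Hence

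$$\|U\|_2\lesssim R\ell^{1/2},\qquad\|Y\|_2\lesssim R\ell^{3/2},\qquad\|U-U^1\|_1\lesssim R^2\ell^2 .$$

Take $K=1/\ell$, so that $|U|\lesssim K$. Then (A3) gives $|Q|\lesssim R^2\ell^2$, while $|P|\lesssim R\|U\|_2K^{-1/2}\lesssim R^2\ell$. Since $R^2\ell^2=\eta R$,

$$|\mathcal D(\tau)-\mathcal D(s)|\lesssim\eta R,\qquad\int_s^\tau|\langle h,e^{iX}-e^{iX^0}\rangle|\,d\tau'\le\ell\|h\|_2\sup\|Y\|_2\lesssim|\gamma|\eta R .$$

Because $\int_0^\tau(T-\tau')|a|\,d\tau'\lesssim1$, both $\|Y\|_{C_b^2}$ and $\int_0^\tau\|I_1\|_{C_b^2}$ are bounded independently of $R$. So (A1) also gives $\|U_\tau\|_{H^2}\le C\|a\|_{L^2(0,\tau)}$. By (A2), $|(\xi-h)(\Psi_\tau)|\le CR\ell^{3/2}=o(R)$. The term containing $\epsilon$ is $o(R)$ as well. Altogether,

$$\Big|a(\tau)-\tfrac32R\,\frac{\tau-s}{\ell}\Big|\lesssim\eta R .$$

For small $\eta$, the bound $|a|<2R$ persists up to $T$, and $|a(T)|\ge R$. This completes the proof of Theorem 2. ∎

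### Appendix E: Convergence of the $N$-body dynamics

*Step 1: an exact fixed-point equation.* Let $A_n=N^{-1}\sum_je^{inq_j}$ and $a_n=Ju_nA_n/\delta^2$, so that $a_1=Ja^N$. In the variables (3), the particles follow exactly the flow of Appendix A. Let $\mu_N$ be their initial empirical measure, whose mean is $\delta F(\delta v)dz$, and put

$$\xi_N={\rm sgn}(\kappa)\sqrt{\frac{N}{\delta F(0)}}\,(\mu_N-\mathbb E\mu_N).$$

Area preservation gives $\int F(\delta V)e^{inX}dz=0$, so

$$A_n=\kappa\delta^3\big[\langle r_\delta,e^{inX}\rangle+\sigma\xi_N(e^{inX})\big].$$

A direct computation gives $u_n\kappa\delta\langle r^1_\delta,e^{inX^0}\rangle=G_n^\delta*a_n$, where $G_n^\delta=\delta^{-1}G_n(\cdot/\delta)$ and $*$ is convolution on $[0,\tau]$. Hence

$$a_n-G_n^\delta*a_n=\kappa\delta(u_1\epsilon a_n+u_n\Sigma_n),\qquad\Sigma_n=\int\big(r_\delta e^{inX}-r^1_\delta e^{inX^0}\big)dz+\sigma\xi_N(e^{inX}).$$

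We use the Paley–Wiener theorem [18]: if $G\in L^1(\mathbb R_+)$ and its Laplace transform satisfies $\hat G\neq1$ on ${\rm Re}\,\lambda\ge0$, then $(1-\hat G)^{-1}=1+\hat\Gamma$ with $\Gamma\in L^1$. It applies to $\Lambda_n$ for $n\ge2$. It also applies to $(1+1/\lambda)\Lambda_1$, because $\Lambda_1/\lambda$ is the transform of $\int_t^\infty G_1$ and $\Lambda_1'(0)\ne0$.

Call the resulting kernels $\Gamma_n$, and set $\mathcal R_ny=y+\Gamma_n^\delta*y$. These causal operators are bounded in the supremum norm, uniformly in $\delta$ and, since $\|G_n\|_{L^1}\to0$, in $n$. For continuous $y$ with $y(0)=0$, $\kappa u_1\mathcal R_1y\to y/\gamma$ uniformly. Using (A4), we obtain $\mathbf a=\mathcal T_N\mathbf a$, where

$$(\mathcal T_N\mathbf a)_n=\kappa\mathcal R_n\Big[\delta(u_1\epsilon a_n+u_n\Sigma_n)+\mathbf 1_{n=1}\,u_1\Big(\epsilon\int_0^\tau a_1ds+\mathcal D_\delta[\mathbf a]+\sigma\xi_N(\Psi_\tau)\Big)\Big].\tag{E1}$$

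*Step 2: the noise.* Independence of the particles gives

$$\mathbb E|\xi_N(\phi)|^2\le C\|\phi\|_2^2,\qquad\mathbb E|\xi_N(\phi)|^4\le C\|\phi\|_2^4+C(N\delta)^{-1}\|\phi\|_4^4 .$$

The first bound and the Hilbert–Schmidt embedding make $\xi_N$ tight in $\mathcal X'$. For $B_N=\xi_N(\Psi^0)$, the second gives $\mathbb E|B_N(\tau)-B_N(s)|^4\le C|\tau-s|^2$, hence tightness in $C([0,T])$. Since $\delta\to0$ and $N\delta\to\infty$, Lindeberg's theorem applies to bounded $\phi\in L^2$, and the limiting covariance is that of $\xi$. Thus $(\xi_N,B_N)\to(\xi,B)$ in law.

Two further quantities tend to zero in probability. The first is $\delta\|\xi_N\|_{H^{-2}}$, because $\mathbb E\|\xi_N\|^2_{H^{-2}}\le C/\delta$. The second is

$$\varepsilon_N=\delta\sum_nn^{10}|u_n|\sup_{\tau\le T}|\xi_N(e^{inX^0_\tau})| .$$

To see this, let $y_n(t)=N^{-1/2}\sum_je^{in(q_j(0)+p_j(0)t)}$. Then $\mathbb E|y_n|^4\le C$ and $\mathbb E|y_n'|^4\le Cn^4$. Integrating the derivative of $|y_n|^4$ gives $\mathbb E\sup_{t\le T/\delta}|y_n|^4\le Cn/\delta$, so $\mathbb E\,\varepsilon_N\le C\delta^{1/4}$.

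By Skorokhod's theorem we may assume that all these convergences hold almost surely. We fix a realization.

*Step 3: the terms $\delta\Sigma_n$.* We have

$$\delta\Sigma_n=\int e^{inX^0}\big[\delta\varphi_\delta\,(Ue^{inY}-U^1)+\delta\omega_\delta U^2e^{inY}\big]dz+\sigma\delta\,\xi_N(e^{inX}-e^{inX^0})+\sigma\delta\,\xi_N(e^{inX^0}).$$

The factor $\delta\varphi_\delta=-F'(\delta v)/\kappa$ is bounded and tends to zero locally uniformly. As in Lemma 1(c), the integral is quadratic uniformly in $\delta$, and for fixed $\mathbf a$ it tends to zero uniformly in $\tau$. The second term is tame, with a constant proportional to $\sigma\delta\|\xi_N\|_{H^{-2}}$. The third is independent of $\mathbf a$ and is controlled by $\sigma\varepsilon_N$. All constants grow polynomially in $n$, so they are summable against $n^{10}|u_n|$.

*Step 4: stability and consistency.* By Step 3 and Lemma 1, for paths bounded by $R$,

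$$\sup_{[0,\tau]}|\mathcal T_N\mathbf a-\mathcal T_N\tilde{\mathbf a}|\le C\delta\sup_{[0,\tau]}|\mathbf a-\tilde{\mathbf a}|+C\|\mathbf a-\tilde{\mathbf a}\|_{L^2(0,\tau)},\tag{E2}$$

with $C$ independent of $N$.

For part (a) of Theorem 1, $\sigma=1$. Let $\tilde{\mathbf a}=(a,0,0,\dots)$, where $a$ solves Eq. (6), and take $R=1+\sup_{[0,T]}|a|$. By Step 3 and $\mathcal D_\delta\to\mathcal D$, Eq. (E1) shows that $\mathcal T_N\tilde{\mathbf a}\to\tilde{\mathbf a}$ uniformly. Gronwall's lemma in (E2) gives

$$\sup|\mathbf a-\tilde{\mathbf a}|\le C\sup|\mathcal T_N\tilde{\mathbf a}-\tilde{\mathbf a}|\to0$$

until $|\mathbf a|$ reaches $R$. For large $N$ it therefore does not reach $R$ on $[0,T]$. Since $J\to1$, $a^N\to a$.

For part (b), the same argument with $\tilde{\mathbf a}=0$ gives $\sup|\mathbf a|=O(\sigma)$. The quadratic terms of (E1), and the parts of the noise terms that depend on $\mathbf a$, are then $O(\sigma^2)$. So $\mathbf a/\sigma$ solves the remaining linear equation up to an error $O(\sigma)$. That equation obeys (E2), and $(y,0,0,\dots)$ solves it up to $o(1)$, where $y$ is the Gaussian process of Theorem 1(b). Hence $a^N/\sigma\to y$. ∎
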